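# Superconducting long-range order in a two-dimensional CuO Hubbard model with purely repulsive Coulomb interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A multiband Hubbard model on a square array of O–Cu–O units is proved to have a superconducting ground state. The Hamiltonian contains only one-body terms, positive on-site repulsions and the interaction $Ve^{-r/\lambda}/r$. Every range $\lambda$ is allowed, including the unscreened case. In the atomic limit a charge transfer from copper to oxygen binds the holes in pairs. At fixed small hopping the pairs have off-diagonal long-range order in the thermodynamic limit. The proof rests on an infrared bound for pairs that follows from single-particle hopping alone. The lattice is designed to be reflection positive, and the uniform CuO$_2$ plane is not covered.

PACS Indices: 74.20.Mn, 71.10.Fd, 75.10.Jm

&nbsp;

Whether repulsion alone can produce a superconductor is a basic question raised by the cuprates. In the three band model,$^1$ the Cu–O repulsion can bind holes by transferring charge to the oxygens, but it also favors phase separation.$^2$ Riera and Dagotto$^3$ proposed that a long-range repulsion removes the phase separation and leaves a condensate of pairs. Their evidence for the condensate came from a ring of six cells, and its extension to two dimensions was a qualitative argument.

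Pairing from repulsion has since been derived at weak coupling,$^4$ for weakly coupled clusters$^5$ and at strong coupling.$^6$ In these works the last step, from a pairing instability or an effective Hamiltonian to long-range order, is not proved. The known proofs of off-diagonal long-range order (ODLRO) use pair hopping and related terms,$^7$ or an attraction.$^8$ The strongest of them, by Mishra and Senthilkumar,$^9$ treats the half-filled attractive Hubbard model at large $|U|$. For the half-filled bipartite model with only on-site repulsion, ODLRO has been ruled out.$^{10}$

In this paper ODLRO is proved for a model with the interactions of Ref. 3. To our knowledge it is the first such proof for lattice fermions whose interactions are all density-density repulsions.

Let $x$ run over an $L\times L$ periodic square lattice, with $L\equiv2 \pmod 4$, $N=L^2$ and $(-1)^x=(-1)^{x_1+x_2}$. Each cell is a vertical column of four orbitals $i=(x,l)$ at positions $(\ell x,z_l)$. The orbitals $l=1,2,3$ are O, Cu, O, at heights $-1,0,1$. The orbital $l=0$, at height $D$, is called the link. The Hamiltonian for the holes is

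$$
\begin{aligned}H={}&\sum_{x,l,m,\sigma}(-1)^xT_{lm}c^\dagger_{xl\sigma}c_{xm\sigma}-t\sum_{\langle xy\rangle\sigma}\eta_{xy}(c^\dagger_{x0\sigma}c_{y0\sigma}+{\rm h.c.})\\&+\sum_iU_l(n_{i\uparrow}-\tfrac12)(n_{i\downarrow}-\tfrac12)+\frac12\sum_{i\ne j}v(d_{ij})\,q_iq_j ,\qquad v(r)=\frac{Ve^{-r/\lambda}}{r}.\end{aligned}\tag{1}
$$

Here $T$ is real and symmetric, $U_1=U_3=U_p$ and $U_2=U_d$. The sign $\eta_{xy}$ is $1$ on bonds along $x_1$ and $(-1)^{x_1}$ on bonds along $x_2$. Charges are measured from an ionic background: $q_i=n_i-1$ on Cu and O, and $q_{x0}=n_{x0}-1+(-1)^x$. The interaction is summed over periodic images. For $\lambda=\infty$ the sum between different columns is defined with the screening length $\ell L$, which diverges with the system.

Let $\langle\cdot\rangle$ be the zero temperature limit of the Gibbs state on Fock space, that is, the equal mixture of the ground states. Let $\Delta_x=c_{x0\downarrow}c_{x0\uparrow}$.

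**Theorem.** *Let $0<\lambda\le\infty$, $V>0$, $0<U_d<2v(1)$ and $0<U_p\le v(1)/2$. There exist $T^0$, $\mu$, $U_0>0$, $D>1$ and $t_*,\kappa_*>0$ such that, for $0<t<t_*$, $T_{lm}=T^0_{lm}+\mu t^2\delta_{lm}$ and $\ell\ge V/(\kappa_*t^2)$,*

$$
\liminf_{L\to\infty}\frac1{N^2}\sum_{x,y}\langle\Delta_x^\dagger\Delta_y\rangle\ \ge\ 4\times10^{-5}.\tag{2}
$$

All couplings are held fixed as $L\to\infty$. For $\lambda=\infty$, the values $U_d=7$, $U_p=1$ of Ref. 3 are allowed for every $V>3.5$.

We start by making the cells identical. Put $c=f$ on even cells and $c=if^\dagger$ on odd cells. With $T=T^0$, every cell then has the same real Hamiltonian $h$, up to a constant. Let $g_a$ run over the four link operators $f_\uparrow,f_\downarrow,f^\dagger_\uparrow,f^\dagger_\downarrow$. The hopping on a bond $b=\langle xy\rangle$ is $tK_b$, where

$$
K_b=-i\,o_{xy}\sum_ag_{xa}g_{ya},\qquad o_{xy}=(-1)^x\eta_{xy}=-o_{yx}.\tag{3}
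$$

The product of the $o_{xy}$ is $-1$ around each plaquette and around each straight winding loop. Two sign patterns with these products differ by a change $f_x\to\pm f_x$ on whole cells, which leaves even cell operators unchanged. Correlations of such operators are therefore invariant under translations and under $x_1\leftrightarrow x_2$.

Consider first the atomic limit of one O–Cu–O unit. With $v_n=v(n)$, so that $v_2\le v_1/2$, its energy is

$$
v_1q_2(q_1+q_3)+v_2q_1q_3+\tfrac12U_dq_2^2+\tfrac12U_p(q_1^2+q_3^2).
$$

If $q_2=-1$, raising $q_1$ or $q_3$ lowers the energy, so the minimum is $-2v_1+v_2+U_d/2+U_p$. The case $q_2=1$ is symmetric. For $q_2=0$ the minimum is $\min(0,U_p-v_2)$, which is strictly larger. The ground states are thus $(n_1,n_2,n_3)=(0,2,0)$ and $(2,0,2)$. Holes enter two at a time, and in doing so they empty the copper.

Now add a small Cu–O hopping $-t_{pd}<0$. These states become singlets $|2\rangle$ and $|4\rangle$. They remain degenerate by particle-hole symmetry and are separated from the others by a gap. Call this Hamiltonian $h_3$, with its minimum set to zero.

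Next couple the link by $-t'\sum_\sigma(f^\dagger_\sigma d_\sigma+{\rm h.c.})$, where $d=f_2+\vartheta f_3$. Take $U_0=t'^3$ and fix $D$ by $v(D)=\nu t'^2$. With $B=|2\rangle\langle4|$, degenerate perturbation theory for the eight low states gives $t'^2$ times

$$
\sum_{n=2,4}|n\rangle\langle n|\,\big[(y_n+\nu y_n')\,n_0+{\rm const}_n\big]-g\,(f^\dagger_\uparrow f^\dagger_\downarrow B+{\rm h.c.})+o(1),
$$

$$
y_n=\langle n|d_\uparrow^\dagger h_3^{-1}d_\uparrow-d_\uparrow h_3^{-1}d_\uparrow^\dagger|n\rangle,\quad y_n'=\sum_{l=1}^3e^{z_l/\lambda}\langle n|q_l|n\rangle,\quad g=2\langle2|d_\downarrow h_3^{-1}d_\uparrow|4\rangle .
$$

At $t_{pd}=\vartheta=0$ we have $y_4<0<y_2$ and $y_4'>y_2'$. For small $t_{pd}$ and $\vartheta$ we may therefore choose $\nu>0$ so that $y_n+\nu y'_n$ is independent of $n$.

We may also arrange that $g\neq0$. Order the fermions first by spin and then along the unit, starting from site 3. By the Perron–Frobenius theorem, $|2\rangle$ and $|4\rangle$ have positive components, and $h_3^{-1}$ has positive entries in the intermediate three-hole sector. The matrix elements of $f_{3\sigma}$ between two given sectors have a single sign. Hence the coefficient of $\vartheta^2$ in $g$ is nonzero, and $g$ vanishes for at most two values of $\vartheta$.

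Level shifts of order $t'^2$ on the link and on the unit now make the low-energy Hamiltonian, up to a constant and an error $o(t'^2)$, a positive multiple of the boson-fermion model$^{11}$

$$
n_0+2r^2B^\dagger B-2r(f^\dagger_\uparrow f^\dagger_\downarrow B+{\rm h.c.}),\qquad p\equiv\frac{r^2}{1+r^2}=\frac1{200}.\tag{4}
$$

Its ground states are $|2\rangle$ and $\sqrt{1-p}\,|4\rangle+\sqrt p\,f^\dagger_\uparrow f^\dagger_\downarrow|2\rangle$, and its gap is 1. A uniform shift $o(t'^2)$ restores their exact degeneracy at small $t'>0$. We obtain a cell with $h\ge0$ and a gap $\Gamma$, whose kernel is spanned by real singlets $|-\rangle$ and $|+\rangle$ with two and four $f$ particles.

The motion of pairs is governed by the link propagators

$$
F(\tau)=\langle-|f_\downarrow e^{-\tau h}f_\uparrow|+\rangle,\quad G^>_\pm(\tau)=\langle\pm|f_\uparrow e^{-\tau h}f_\uparrow^\dagger|\pm\rangle,\quad G^<_\pm(\tau)=\langle\pm|f_\uparrow^\dagger e^{-\tau h}f_\uparrow|\pm\rangle ,
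$$

through the constants

$$
J=4\int_0^\infty F^2d\tau,\qquad \zeta=\frac2J\int_0^\infty\big[(G^>_+-G^>_-)^2+(G^<_+-G^<_-)^2\big]d\tau .
$$

For Eq. (4), $F=\sqrt p\,e^{-\tau}$ and $G^<_+-G^<_-=pe^{-\tau}$. Also

$$
|G^>_+-G^>_-|=e^{-\tau}\big[1-(1-p)e^{-2r^2\tau}\big]\le p(1+2\tau)e^{-\tau}.
$$

Thus $\zeta\le3p$. Both $\zeta$ and $F(0)$ are independent of the energy unit, and by dominated convergence they approach their values for Eq. (4) as $t'\to0$. We fix $t'$ so that

$$
\zeta\le1/50,\qquad F(0)^2\ge1/250 .\tag{5}
$$

The cell is now fixed. Constants $C$ below depend only on the cell.

We turn to the repulsion between cells. Put $\kappa=V/(\ell t^2)\le1$ and $q_x=\sum_lq_{xl}$. Let $\Lambda\le L$ be the screening length in units of $\ell$. The repulsion equals $t^2(W+R)$, with

$$
W=\tfrac12\sum_xq_x\phi_x,\qquad \phi_x=\sum_{y\ne x}u(x-y)q_y ,
$$

where $u$ is the periodization of $\kappa e^{-|x|/\Lambda}/|x|$, with $u(0)=0$. The remainder $R$ contains the interaction of a cell with its own images and the corrections due to height differences, which are $O(\kappa|x-y|^{-3})$. The terms of $R$ touching any one cell have total norm at most $C\kappa$. For $k\in[-\pi,\pi]^2$,

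$$
\hat u(k)=\kappa\big[2\pi(k^2+\Lambda^{-2})^{-1/2}+O(1)\big].\tag{6}
$$

This follows from $e^{-r/\Lambda}/r=\int_0^\infty(\pi a)^{-1/2}e^{-ar^2-1/(4a\Lambda^2)}da$ by Poisson summation for $a<1$. In particular $W\ge-C\kappa N$.

Now let the holes hop between cells. Let $P_x$ project on the kernel of $h_x$. Put $Q_x=1-P_x$, $P_b=P_xP_y$, $Q_b=1-P_b$ and $h_b=h_x+h_y$. Define pseudospins by $S_x^+=|+\rangle\langle-|$ on even cells and $S_x^+=|-\rangle\langle+|$ on odd cells. Then $S^+_x$ adds two holes, and $q_xP_x=2S^3_x$. From Eq. (3),

$$
\begin{aligned}-P_bK_bh_b^{-1}K_bP_b&=-\int_0^\infty d\tau\sum_{a,a'}(Pg_ae^{-\tau h}g_{a'}P)_x(Pg_ae^{-\tau h}g_{a'}P)_y\\&=-J(S^1_xS^1_y+S^2_xS^2_y-\zeta S^3_xS^3_y)+\cdots .\end{aligned}\tag{7}
$$

The dots stand for a constant and a multiple of the number of $f$ particles. We choose $\mu$ to cancel the latter in the sum over bonds.

To control the errors we use a local Schrieffer–Wolff transformation.$^{12}$ Let $A_b=P_bK_bh_b^{-1}-h_b^{-1}K_bP_b$. Let $\mathcal U=\prod_be^{tA_b}$, with the bonds arranged in four layers of disjoint bonds, each of period two. Since $[h_b,A_b]=-K_bP_b-P_bK_b$,

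$$
\mathcal U^\dagger\big[H-t^2(W+R)\big]\mathcal U=\sum_xh_x+t\sum_bQ_bK_bQ_b+t^2H_2+O(t^3).\tag{8}
$$

Both $H_2$ and the remainder are sums of terms of bounded range. A term of $H_2$ built from two different bonds changes the parity of some cell, so it vanishes between the projectors $P$. The other terms project onto Eq. (7) and the $\mu$ term.

Let $\psi$ be the normalized projector on the ground states, regarded as a Hilbert–Schmidt vector, so that $\langle A\rangle=\langle\psi,A\psi\rangle$. Put $\hat H=H-E_0\ge0$, and $e_\alpha=\langle S^\alpha_xS^\alpha_y\rangle$ on a bond. Conservation of hole number gives $e_1=e_2$.

As a trial state, apply $\mathcal U$ to the product state with all $S^1_x=\frac12$. Its connected charge correlations have finite range, and its mean charge is neutral and of period two. By Eq. (6) it has $\langle W\rangle\le C\kappa N$. It gains $Jt^2/4$ per bond from Eq. (7).

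On the other hand, the first two terms of Eq. (8) exceed $(\Gamma/2)\sum_xQ_x$ for small $t$, and $\mathcal U$ changes local operators by $O(t)$. Comparing energies and using translation invariance gives the first two bounds in

$$
\|Q_x\psi\|\le Ct,\qquad\langle W\rangle\le CN,\qquad 2e_1-\zeta e_3\ge\tfrac14-C(t+\kappa).\tag{9}
$$

The first bound lets us replace each term of $H_2$ by its projection with error $O(t)$. The same comparison then gives the third.

For $\lambda=\infty$, Eqs. (6) and (9) already exclude phase separation. With the convention $q_k=N^{-1/2}\sum_xe^{ikx}q_x$, they give

$$
N^{-1}\sum_{|k|<k_0}\|q_k\psi\|^2\le C(k_0+L^{-1})/\kappa ,
$$

so the charge density has no weight at macroscopic wavelengths.

Energy estimates cannot establish ODLRO, because a small error per cell may destroy order at long distances. We need an infrared bound for $H$ itself. The usual derivation$^{13}$ requires a term that couples the order parameters of neighboring sites, and Eq. (1) has none. We use instead the reflection positivity of the hopping at flux $\pi$, due to Lieb,$^{14}$ together with a pair field smeared in imaginary time.$^{15}$

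Cut the torus into two halves by a mirror through the midpoints of bonds. Let $\theta$ be the antilinear automorphism that sends each $f$ to its mirror image. It reverses the charges $q_i$. We may take $o_{x,\theta x}=1$ on the cut bonds, with $x$ on the left, and $o_{\theta x,\theta y}=-o_{xy}$ on the others, because this pattern has the required products.

The kernel $v({\bf r},\theta{\bf r}')$ on the left half is positive semidefinite. Indeed, by the method of images it is a positive multiple of the Neumann minus the Dirichlet Green function of the screened Poisson equation.$^{16}$ Writing it as a Gram matrix, we obtain

$$
H=H_L+\theta H_L-it\sum_{x,a}g_{xa}\,\theta g_{xa}-\sum_mC_m\,\theta C_m .\tag{10}
$$

Here $x$ runs over the left cells that touch the cut, and the $C_m$ are real linear combinations of left charges.

Work at inverse temperature $\beta$, with partition function $Z$ and fermionic time ordering $\mathcal T$. Let $X$ and $Y$ be even polynomials in the left fields at arbitrary times. Expand $e^{-\beta H}$ in the last two terms of Eq. (10). Terms with an odd number $n$ of hops have zero trace. For even $n$,

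$$
\prod_{j=1}^n(ig_j\theta g_j)=g_1\cdots g_n\,\theta(g_1\cdots g_n).
$$

The trace then factorizes into a left trace and the complex conjugate of a left trace. Therefore

$$
\langle\mathcal T X\,\theta Y\rangle_\beta=\langle\Omega_Y,\Omega_X\rangle ,\tag{11}
$$

$$
\Omega_X(z_1..z_n;z'_1..z'_{n'})=\Big(\frac{t^n}{Z\,n!\,n'!}\Big)^{1/2}{\rm Tr}_L\,e^{-\beta H_L}\,\mathcal T\,g(z_1)\cdots g(z_n)\,C(z_1')\cdots C(z'_{n'})\,X .
$$

In the last formula fields evolve with $H_L$, and each $z$ or $z'$ denotes an index and a time.

The vector $\Omega_X$ is antisymmetric in the $z$ and symmetric in the $z'$. It thus lies in an auxiliary Fock space, and the factorials make all moments of its particle number finite. Annihilation operators on this space insert fields:

$$
\mathsf a(z_2)\mathsf a(z_1)\Omega_X=t\,\Omega_{g(z_1)g(z_2)X},\qquad \mathsf a(z')\Omega_X=\Omega_{C(z')X}.
$$

So if $\mathcal B$ is quadratic in the boundary $g$'s, or linear in the $C$'s, then $\Omega_{\mathcal BX}=\mathsf b\,\Omega_X$ for an operator $\mathsf b$ built from annihilators. By Eq. (11), $\theta\mathcal B$ acts as $\mathsf b^\dagger$, placed to the left of $\mathsf b$. Expanding the squares, with $\Omega=\Omega_1$, gives the identity

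$$
\begin{aligned}{\rm Re}\langle\mathcal T(X+\theta Y+\mathcal B-\theta\mathcal B)^2\rangle_\beta={}&\tfrac12\langle\mathcal T(X+\theta X)^2\rangle_\beta+\tfrac12\langle\mathcal T(Y+\theta Y)^2\rangle_\beta\\&+\langle\Omega,[\mathsf b,\mathsf b^\dagger]\Omega\rangle-\|\Omega_X-\Omega_Y+(\mathsf b-\mathsf b^\dagger)\Omega\|^2 .\end{aligned}\tag{12}
$$

A square integrable antisymmetric kernel can be brought to the form $\mathsf b=\sum_jr_j\mathsf a_{2j}\mathsf a_{2j-1}$, with orthonormal modes and $r_j\ge0$. Hence

$$
[\mathsf b,\mathsf b^\dagger]=\sum_jr_j^2(1-\mathsf n_{2j}-\mathsf n_{2j-1})\le\|\mathsf b^\dagger|0\rangle\|^2 .\tag{13}
$$

This inequality takes the place of a pair hopping term.

Fix a large time $\delta<\beta/2$. Let $J_\delta=4\int_0^\delta F^2$ and $w(\tau)=F(|\tau|)/J_\delta$ for $|\tau|\le\delta$. With the link fields of cell $x$ extended antiperiodically in time, define

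$$
\Phi_x=\int_0^\beta\! ds\int_{-\delta}^{\delta}\!d\tau\,w(\tau)\big[f_\downarrow(s+\tfrac\tau2)f_\uparrow(s-\tfrac\tau2)+f^\dagger_\uparrow(s+\tfrac\tau2)f^\dagger_\downarrow(s-\tfrac\tau2)\big].
$$

For $\mathcal B=\sum_xj_x\Phi_x$ on the boundary, with real $j_x$, the right side of Eq. (13) is

$$
2\beta t^{-2}\|w\|_2^2\sum_x j_x^2=\frac{\beta}{t^2J_\delta}\sum_x j_x^2 .
$$

For a real bond field $j_{xy}=-j_{yx}$ put

$$
\mathcal Q(j)={\rm Re}\Big\langle\mathcal T\Big(\sum_{\langle xy\rangle}j_{xy}(\Phi_x-\Phi_y)\Big)^2\Big\rangle_\beta-\frac{\beta}{t^2J_\delta}\sum_{\langle xy\rangle}j_{xy}^2 .
$$

Equations (12) and (13) give $\mathcal Q(j)\le\frac12\mathcal Q(j^L)+\frac12\mathcal Q(j^R)$. Here $j^L$ and $j^R$ are the mirror extensions of the two halves of $j$, set to zero on the cut.

Among the maximizers of $\mathcal Q$ with all $|j_{xy}|\le1$, take one with the fewest nonzero bonds.$^{13}$ If it had a nonzero bond, a cut through that bond would produce a maximizer with fewer. Hence $\mathcal Q\le0$. Taking for $j$ the gradients of $\cos kx$ and $\sin kx$, and writing $\gamma=\frac12(\cos k_1+\cos k_2)$, we find for $k\neq0$

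$$
\frac1{\beta N}\sum_{x,y}\cos k(x-y)\,{\rm Re}\langle\mathcal T\Phi_x\Phi_y\rangle_\beta\le\frac1{4t^2J_\delta(1-\gamma)} .\tag{14}
$$

No expansion in $t$ has been used to derive Eq. (14).

To pass to the ground state, split the left side according to the separation of the two times $s$. Separations below $\delta$ contribute at most a constant $C_\delta$ to each $\beta^{-1}\langle\mathcal T\Phi_x\Phi_y\rangle_\beta$, by Hölder's inequality for traces. At larger separations the two pairs do not interlace, and each acts as the Hermitian operator

$$
Y_x=\int_0^\delta d\tau\,w(\tau)\sum\pm\,e^{\tau H/2}g\,e^{-\tau H}g'\,e^{\tau H/2}.
$$

The sum has $(g,g')=(f_\downarrow,f_\uparrow)$ and $(f^\dagger_\uparrow,f^\dagger_\downarrow)$ with a plus sign, and the reversed pairs with a minus sign. This part of the integrand in Eq. (14) is nonnegative, so Fatou's lemma applies as $\beta\to\infty$. With $\xi_x=e^{-\delta\hat H/2}Y_x\psi$ and $\chi_k=\langle\xi_k,\hat H^{-1}\xi_k\rangle$, it gives

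$$
\tfrac12(\chi_k+\chi_{-k})\le\frac1{8t^2J_\delta(1-\gamma)}+\sum_xa(x)\cos kx,\qquad|a(x)|\le C_\delta .\tag{15}
$$

No decay of $a(x)$ will be needed.

The same identity controls the potential $\phi_x$, whose norm diverges with $L$ when $\lambda=\infty$. Let $\rho$ be a unit charge spread uniformly on a disc of radius $\ell/4$ in the mirror plane, centered on a cut bond at height zero. Put $\Psi=\sum_i(v*\rho)({\bf r}_i)q_i$.

Including $\rho$ in the Gram matrix shows that $\int_0^\beta\Psi(s)\,ds=\mathcal B-\theta\mathcal B$, with $\mathcal B$ linear in the $C$'s and $[\mathsf b,\mathsf b^\dagger]=\beta(\rho,v*\rho)\le C\beta t^2$. Equation (12) with $X=Y=0$ yields $\langle\Psi\psi,\hat H^{-1}\Psi\psi\rangle\le Ct^2$. The change of $v*\rho$ along a hop at a distance of $r$ cells is at most $Ct^2/(1+r)^2$, which is square summable. Hence

$$
\langle\Psi\psi,\hat H\Psi\psi\rangle=\tfrac12\langle[\Psi,[H,\Psi]]\rangle\le Ct^4 ,
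$$

and the Schwarz inequality gives $\|\Psi\psi\|^2\le Ct^3$.

Now average $\Psi$ over two opposite bonds of the cell $x$. The coefficients of this average differ from those of $t^2\phi_x$ by $O(t^2(1+r)^{-3})$, which is summable. Therefore

$$
\|\phi_x\psi\|\le Ct^{-1/2}.\tag{16}
$$

We can now identify $\xi_x$. If $A=AP_x$ is an operator of cell $x$, then $(\hat H-h_x)A\psi=[H-h_x,A]\psi$. By Eq. (16) this vector has norm at most $Ct\|A\|$. The same holds for $e^{-sh_x}A$, so Duhamel's formula gives

$$
\|e^{-\tau\hat H}A\psi-e^{-\tau h_x}A\psi\|\le C\tau t\|A\| .
$$

The vector $\xi_x$ is an integral of terms $e^{-(\delta-\tau)\hat H/2}g\,e^{-\tau\hat H}g'\psi$. Replace $\psi$ by $P_x\psi$, using Eq. (9), and then replace each $\hat H$ by $h_x$. The component of the result in the range of $P_x$ is exactly $S^1_x\psi$, by the normalization of $w$. The other component is suppressed by $e^{-\Gamma(\delta-\tau)/2-\Gamma\tau}$. Thus

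$$
\|\xi_x-S^1_x\psi\|\le Ce^{-\Gamma\delta/2}+C_\delta t .\tag{17}
$$

We also need an $f$-sum rule. Let $\tilde S_x=\mathcal US^1_x\mathcal U^\dagger$, which has bounded range and equals $S_x^1+O(t)$. Let $\mathcal F_k=\langle\tilde S_k\psi,\hat H\tilde S_k\psi\rangle\ge0$, so that

$$
\mathcal F_k+\mathcal F_{-k}=N^{-1}\sum_{x,y}e^{ik(y-x)}\langle[\tilde S_x,[H,\tilde S_y]]\rangle .
$$

An overbar will denote $N^{-1}\sum_{k\ne0}$. Put $\alpha=e_1-\zeta e_3$ and $\alpha'=\zeta e_1-e_3$. We claim that, for every even weight with $0\le\omega(k)\le|k|^{-1/2}$,

$$
t^{-2}\,\overline{\omega\mathcal F}\le2J\,\overline{\omega(\alpha+\alpha'\gamma)}+C(\kappa+\sqrt t).\tag{18}
$$

For the short-range part of $H$, conjugate with $\mathcal U$ and use Eq. (8). The operators $S^1_x$ commute with every $h_y$ and $Q_b$. So the first term of Eq. (8) drops out, and the second contributes $O(t^3)$ by Eq. (9). Up to another $O(t^3)$, $H_2$ may be replaced by the spin Hamiltonian (7), whose double commutator has mean $4J(\alpha+\alpha'\gamma)$. The term $t^2R$ contributes $O(\kappa t^2)$.

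It remains to treat $W$. If $\tilde S_x$ and $\tilde S_y$ have disjoint supports,

$$
[\tilde S_x,[W,\tilde S_y]]=\sum_{x',y'}u(x'-y')\,[\tilde S_x,q_{x'}]\,[q_{y'},\tilde S_y].
$$

Extending this expression to all $x,y$ costs $O(\kappa)$. Only finitely many offsets $x'-x$ and $y'-y$ occur. For each of them, the Schwarz inequality and Parseval's identity bound the Fourier sum by $N^{-1}\sum_{k'}|\hat u(k-k')|\,s(k')$, with $s\ge0$ and $N^{-1}\sum s\le C$. By Eq. (6), the average of $|k|^{-1/2}|\hat u(k-k')|$ over $k\ne0$ is at most $C\kappa$, uniformly in $k'$. This part therefore contributes $O(\kappa)$ to Eq. (18).

If the supports overlap, the double commutator is

$$
\sum_{x'}[\tilde S_x,[q_{x'},\tilde S_y]]\,\phi_{x'}+O(\kappa).
$$

By Eq. (16), replacing $\tilde S$ by $S^1$ changes its mean by $O(\sqrt t)$. What remains is $-2\delta_{xy}S^3_x\phi_x$. By Eqs. (9) and (16), $2S^3_x$ may be replaced by $q_x$ at the same cost. The sum over $x$ then gives $-2\langle W\rangle/N\le C\kappa$. This proves Eq. (18).

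We finally bound the pairing correlations, adapting the sum rule of Kennedy, Lieb and Shastry.$^{17}$ Let $M^2=N^{-2}\|\sum_xS^1_x\psi\|^2$ and $\gamma_+=\max(\gamma,0)$. Fix a small $\epsilon>0$. Below, $o(1)$ denotes terms bounded by $C_{\delta,\epsilon}(\kappa+\sqrt t)$, plus terms that vanish as $L\to\infty$. By Parseval's identity and Eq. (17),

$$
e_1-M^2=\overline{\gamma\|S^1_k\psi\|^2}\le\overline{\gamma_+|\langle\tilde S_k\psi,\xi_k\rangle|}+Ce^{-\Gamma\delta/2}+o(1).\tag{19}
$$

The Schwarz inequality gives

$$
2\gamma_+|\langle\tilde S_k\psi,\xi_k\rangle|\le\frac{\gamma_+^2\mathcal F_k}{t^2m}+t^2m\chi_k,\qquad m(k)=\frac{4J}3\gamma_+\sqrt{1-\gamma^2}+\epsilon(1-\gamma)^{1/4}.\tag{20}
$$

Both terms will be expressed through the integral$^{17,18}$

$$
I=\int\frac{d^2k}{(2\pi)^2}\,\gamma_+\sqrt{\frac{1+\gamma}{1-\gamma}}<0.65 .
$$

For the first term, begin by applying Eq. (18) to a multiple of the indicator function of $\gamma\le-1+\epsilon$. Since $\mathcal F\ge0$, this gives $\alpha'\le\alpha+\epsilon+o(1)$. Next apply it to $\gamma_+^2/m$, which is at most $C\epsilon^{-1}|k|^{-1/2}$. As $\alpha>0$ by Eqs. (5) and (9), the first term of Eq. (20) has average at most $\frac32(\alpha+\epsilon)I+o(1)$.

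For the second term, note that $m(0)=0$ and that $m$ has an absolutely summable Fourier series. Indeed, $|\gamma|=|\cos\frac{k_1+k_2}2|\,|\cos\frac{k_1-k_2}2|$ has this property, and both roots are absolutely convergent power series in $\gamma$. The last term of Eq. (15) therefore contributes only $O(C_\delta t^2)$. The second term of Eq. (20) thus has average at most $JI/(6J_\delta)+C\epsilon+o(1)$.

Since $J-J_\delta\le Ce^{-2\Gamma\delta}$, Eq. (19) becomes

$$
M^2\ge e_1-I\Big(\frac{3\alpha}4+\frac1{12}\Big)-C(\epsilon+e^{-\Gamma\delta/2})-o(1).\tag{21}
$$

Equations (5) and (9), with $|e_3|\le\frac14$, give $\alpha\le e_1+0.005$ and $e_1\ge0.1225-o(1)$. Up to $o(1)$, the first two terms of Eq. (21) are then at least

$$
0.5125\times0.1225-0.4875\times0.005-0.65/12>0.0061 .
$$

Choosing first $\epsilon$ and $\delta$, and then $t_*$ and $\kappa_*$, we obtain $\liminf M^2\ge0.006$.

To return to the holes, write $\Delta_x=F(0)S^-_x+\Delta_xQ_x+Q_x\Delta_xP_x$. The second term has norm $O(t)$ on $\psi$. The third has correlations $O(t)$ between different cells, since the projector $Q$ of either cell can be moved onto $\psi$. Conservation of hole number gives $\|\sum_xS^-_x\psi\|^2=2N^2M^2+O(N)$. The left side of Eq. (2) is therefore at least $0.012\,F(0)^2-C\sqrt t$. After decreasing $t_*$ this exceeds $F(0)^2/100$, and Eq. (5) completes the proof. ∎

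Summarizing, the charge transfer mechanism with long-range repulsion proposed in Ref. 3 has been shown to produce superconducting order in two dimensions. The result holds for the full fermionic Hamiltonian, in the thermodynamic limit, for screened and unscreened interactions. The price is a special lattice, with staggered cells, flux $\pi$, a weakly repulsive link orbital and widely spaced columns. The thresholds $t_*$ and $\kappa_*$ have not been estimated. Superconductivity of the uniform CuO$_2$ plane at realistic parameters remains open.

&nbsp;
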